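\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ch}{\operatorname{char}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sect}[1]{\par\vskip .6cm\centerline{\bf #1}\par\nobreak\vskip .3cm}
\newcommand{\stm}[1]{\par\medskip{\bf #1}\ }
\newcommand{\pf}{\par\medskip{\it Proof.}\ }
\newcommand{\eop}{\hfill$\square$\par}

\begin{document}

\centerline{\large\bf Two-sided ideals in group algebras of}
\centerline{\large\bf simple algebraic groups and arithmetic groups}
\vskip 15pt
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\Gamma$ be the simple group attached to an isotropic simple algebraic
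group over an arbitrary infinite field $K$, for example $\PSL_n(K)$, and let
$k$ be any field. We solve Kaplansky's problem for these groups: the
augmentation ideal is the only nonzero proper ideal of $k\Gamma$ if and only
if $k$ and $K$ have different characteristics. We also treat Chevalley groups
modulo their centers over number fields, and over rings of $S$-integers with
infinitely many units. For these groups, every nonzero ideal of the group
algebra over any field has finite codimension.
\end{abstract}

\sect{\S1. Introduction}

The two-sided ideals of a group algebra are the annihilators of the
representations of the group. Every normal subgroup gives an ideal, but
there are usually many others, even when the group is simple. A problem
going back to Kaplansky (1965) asks for which groups the augmentation ideal
is the only nonzero proper ideal; see the survey [Z].

We write $\Z,\Q,\R,\C$ and $\F_p$ for the integers and for the fields of
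rational numbers, real numbers, complex numbers and residues modulo $p$.
For a field $k$ and a group $H$, the {\bf augmentation ideal} $\omega(H)$
of the group algebra $kH$ is the span of the elements $h-1$, $h\in H$. An
infinite dimensional algebra is {\bf just infinite} if all its nonzero
ideals have finite codimension.

Bonvallet, Hartley, Passman and Smith [BHPS] showed that algebraically
closed groups and universal groups have Kaplansky's property. For locally
finite groups the problem has been studied in depth by Hartley, Zalesskii
and others. In particular, when $\ch k=0$, the property is known for simple
groups of Lie type over infinite algebraic extensions of finite fields
([HZ], [Z]). Over general fields, Brookes and Evans [BE] studied the ideals
in the group algebra of a vector space which are invariant under linear
groups (see also [PZ]), and Putman and Snowden [PS] proved that the
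Steinberg representation is irreducible. As far as we know, Kaplansky's
problem has remained open for simple algebraic groups over fields that are
not locally finite.

For an arithmetic group of higher rank, the corresponding question is
whether the group algebra is just infinite. This is a ring theoretic
strengthening of the normal subgroup theorem of Margulis. The analogous
question for traces was answered for special linear groups in [B] and [PT],
but those results do not apply to arbitrary ideals. Just infinite group
algebras were discussed in [GMR], and locally finite examples were given in
[BGS]. We know of no earlier example among lattices of higher rank.

In this paper we solve Kaplansky's problem for all isotropic simple
algebraic groups over infinite fields. We also prove that the group algebras
of groups such as $\PSL_n(\Q)$, $\PSL_n(\Z[1/p])$ and $\PSL_n(\Z[\sqrt2])$,
$n\ge2$, are just infinite over every field.

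Our use of finitely generated subgroups resembles that of Guo, Lu and Zhao [GLZ, Lemmas 3.1 and
3.2]. They study modules over the Virasoro algebra indexed by an arbitrary
subgroup of $\C$. Any finite amount of data is captured by a finitely
generated subgroup, to which the known theory applies, and this subgroup is
enlarged whenever more data are needed. We work with an element of an
ideal. We move all of its terms but one into an open Bruhat cell. The
unipotent components of these terms, together with finitely many of their
conjugates under a torus, generate a group which is finite or has a
Noetherian group algebra. Linear algebra over this group algebra removes the
terms in the open cell, and leaves a nonzero element of the ideal supported
on a solvable subgroup.

Section 2 fixes the notation and records the known results that we use.
Section 3 contains the proof, in seven lemmas, followed by the main results
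(Theorems 3.8 and 3.9).

Throughout, an ideal is two-sided unless it is called a left ideal, and
$\supp a$ is the set of group elements which occur in $a\in kH$.

\sect{\S2. Algebraic groups and their unipotent subgroups}

Let $K$ be an infinite field. Let $G$ be a connected, absolutely simple
algebraic $K$-group of adjoint type, with Lie algebra $\g$. We assume that
$G$ is {\bf isotropic}, that is, it contains a nontrivial $K$-split torus.

\stm{Definition 2.1.}{\it $G(K)^+$ is the subgroup of $G(K)$ generated by
the $K$-points of the unipotent radicals of the parabolic $K$-subgroups of
$G$.}

\medskip
For example, $\mathrm{PGL}_n(K)^+=\PSL_n(K)$. The next result is due to
Tits.

\stm{Theorem 2.2 ([Ti]).}{\it The group $G(K)^+$ is simple and Zariski
dense in $G$.}

\medskip
Let $\theta$ be the highest root in the relative root system of $G$. By
[BT, 7.2] there is a $K$-homomorphism $\varphi:\SL_2\to G$ such that
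$\lambda(t)=\varphi(\diag(t,t^{-1}))$ is the coroot $\theta^\vee$. Put
$$n=\varphi\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
We have $\langle\alpha,\theta^\vee\rangle\in\{0,\pm1\}$ for all roots
$\alpha\ne\pm\theta$, so $\lambda$ defines a grading
$\g=\g_{-2}\oplus\dots\oplus\g_2$. Let $L$ be the centralizer of $\lambda$.
Let $U$ and $U^-$ be the unipotent radicals of the two opposite parabolic
subgroups defined by $\lambda$, with Lie algebras $\g_1\oplus\g_2$ and
$\g_{-1}\oplus\g_{-2}$. Let $Z\subset U$ be the root group of $\theta$. The
following facts are standard.

\stm{Theorem 2.3 (see [BT]).}(a) {\it The group $L$ is connected, and
multiplication is an isomorphism from $U^-\times L\times U$ onto an open
subset $\Omega$ of $G$. Moreover $\varphi(\SL_2(K))\subset G(K)^+$,
$n\lambda(t)n^{-1}=\lambda(t)^{-1}$ and $nUn^{-1}=U^-$.}

(b) {\it $Z$ is central in $U$. The groups $Z(K)$ and $U(K)/Z(K)$ are
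$K$-vector spaces on which $\lambda(t)$ acts by $t^2$ and by $t$,
respectively. For $y\in U(K)$, the map
$t\mapsto\lambda(t)y\lambda(t)^{-1}$ is polynomial in $t$ and takes the
value $1$ at $t=0$.}

(c) {\it If $\ch K=0$, then $Z$ is the center of $U$, and the exponential
map identifies $Z$ with the irreducible $L$-module $\g_2$.}

\medskip
Part (c) holds because, by highest weight theory, the $U$-invariants in $\g$
form an irreducible $L$-module, and this module contains $\g_2$.

The group $U(K)$ is nilpotent. It is torsion-free if $\ch K=0$, and it is a
$p$-group if $\ch K=p$. For its finitely generated subgroups we shall use
the following classical facts. Part (a) rests on a theorem of P. Hall.

\stm{Theorem 2.4 (see [P]).}{\it Let $H$ be a finitely generated nilpotent
group.}

(a) {\it If $H$ is torsion-free, then $kH$ is a left and right Noetherian
domain. Hence it has a division ring $D(H)$ of left and right fractions, and
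finitely many nonzero left ideals of $kH$ have nonzero intersection.}

(b) {\it If $H$ is a $p$-group, then it is finite. If also $\ch k\ne p$,
then $e_H=|H|^{-1}\sum_{h\in H}h$ is an idempotent with $e_Hh=e_H$ for all
$h\in H$.}

\medskip
Now let $K$ be a number field and let $G$ be split. Let $\widetilde G$ be
the corresponding simply connected Chevalley group, with root elements
$x_\alpha(r)$, and let $\varphi$ be the standard homomorphism attached to
$\theta$. Let $R$ be the ring of $S$-integers of $K$, for a finite set $S$
of places containing the archimedean ones. We denote by $\Gamma_R$ the image
of $\widetilde G(R)$ in $G(K)$; this is $\widetilde G(R)$ modulo its center.
The group $\Gamma_R$ is Zariski dense in $G$ and is commensurated by $U(K)$
and $U^-(K)$. The group $\Gamma_R\cap U(K)$ is Zariski dense in $U$, and
$\Gamma_R\cap Z(K)=x_\theta(R)$.

The next theorem is due to Tavgen in rank at least $2$. For $\SL_2$ we refer
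to Morgan, Rapinchuk and Sury.

\stm{Theorem 2.5 ([Ta], [MRS]).}{\it If $R^\times$ is infinite, then every
element of $\widetilde G(R)$ is a product of a bounded number of elements
$x_\alpha(r)$ with $r\in R$.}

\medskip
By the Bruhat decomposition the same is true for $\widetilde G(K)$, whose
image in $G(K)$ is $\Gamma_K=G(K)^+$.

\sect{\S3. Ideals of the group algebras}

In the lemmas below, $\Gamma$ is either $G(K)^+$ (the {\bf field case}), or
$\Gamma_R$ for a ring $R$ of $S$-integers with $R^\times$ infinite (the
{\bf arithmetic case}). We fix a field $k$ and {\bf a nonzero ideal $I$ of
$k\Gamma$}. Congruences in $k\Gamma$ are modulo $I$.

The group $G(K)\times G(K)$ acts on $G(K)$ by $(x,y)\cdot g=xgy^{-1}$. This
makes $k\Gamma$ a module over $k(\Gamma\times\Gamma)$, and $I$ is a
submodule. When $\lambda(t)$ is regarded as an element of
$G(K)\times G(K)$, it means $(\lambda(t),\lambda(t))$. Put
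$$\widehat W=U^-(K)\times U(K),\qquad
W=\widehat W\cap(\Gamma\times\Gamma).$$
Every $g\in\Omega(K)$ is uniquely of the form $g=w\cdot\ell$ with
$w\in\widehat W$ and $\ell\in L(K)$. We call $w$ the {\bf unipotent
component} of $g$. Since $\lambda(t)\cdot\ell=\ell$, the element
$w\lambda(t)w^{-1}$ fixes $g$.

\stm{Lemma 3.1.}{\it Let $O$ be a nonempty Zariski open subset of $G$, and
let $g\in\Gamma$. Then $g\equiv v$ for some $v\in k\Gamma$ with
$\supp v\subset O$.}

\pf Let $r=\dim G$. We first show that a product $C_1\cdots C_r$ of
nontrivial conjugacy classes of $G(\overline K)$ is dense. Let $Y_j$ be the
closure of $C_1\cdots C_j$, with $Y_0=\{1\}$. These sets are irreducible.
If $\dim Y_j=\dim Y_{j-1}$, then $Y_{j-1}c=Y_j$ for all $c\in C_j$. Hence
$Y_{j-1}$ is stable under right multiplication by the group generated by
$C_jC_j^{-1}$. This is a nontrivial normal subgroup of the simple group
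$G(\overline K)$, so $Y_{j-1}=G$. Thus the dimensions increase until $G$ is
reached, and $Y_r=G$.

After multiplying a nonzero element of $I$ by a scalar and a group element,
we obtain $1\equiv a$, where $a=\sum_ic_ih_i$ and all $h_i\ne1$. Then
$$g\equiv v:=(x_1ax_1^{-1})\cdots(x_rax_r^{-1})\,g
\qquad\text{for all }x_1,\dots,x_r\in\Gamma.$$
For each of the finitely many sequences $(i_1,\dots,i_r)$, the condition
$$x_1h_{i_1}x_1^{-1}\cdots x_rh_{i_r}x_r^{-1}g\in O$$
defines a nonempty open subset of $G^r$. The dense set $\Gamma^r$ meets the
intersection of these subsets.\eop

\medskip
We begin with fields of positive characteristic. Steps 2 and 3 of the next
proof give a special case of a result of Putman and Snowden [PS] on torus
stable left ideals. We include the short argument.

\stm{Lemma 3.2.}{\it Suppose that $\ch K=p>0$ and $\ch k\ne p$. Then
$\gamma-1\in I$ for some $\gamma\in\Gamma\setminus\{1\}$.}

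\pf Here we are in the field case, so $W=\widehat W$.

{\bf Step 1:} {\it There are $\gamma\in\lambda(K^\times)\setminus\{1\}$ and
a finite subgroup $B$ of $U(K)$ with $e_B(\gamma-1)\in I$.}

By Lemma 3.1, $n\equiv v=\sum_ic_i\,w_i\cdot\ell_i$ with $w_i\in W$ and
$\ell_i\in L(K)$. Choose $\tau\in\lambda(K^\times)$ with $\tau^2\ne1$. By
Theorem 2.4(b), there is a finite subgroup $A$ of $U^-(K)$ such that
$H=A\times n^{-1}An$ contains all the elements $w_i$ and
$\tau w_i\tau^{-1}$. Then
$$e_H\cdot(\tau\cdot v)=\sum_ic_i\,e_H\cdot\ell_i=e_H\cdot v.$$
Since $\tau\cdot n=\tau^2n$, it follows that $I$ contains
$$e_H\cdot(\tau\cdot n-n)=e_A(\tau^2-1)e_An.$$
Let $A'$ be the finite group generated by $A$ and $\tau^2A\tau^{-2}$.
Multiplying by $e_{A'}$ on the left and by $n^{-1}$ on the right, we get
$e_{A'}(\tau^2-1)\in I$. Now conjugate by $n^{-1}$.

{\bf Step 2:} {\it Let $V$ be a $K$-vector space, $C$ a finite subgroup of
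$V$, and $a\in\{1,2\}$. Then the elements $e_{t^aC}$, $t\in K^\times$,
generate the unit ideal of $kV$.}

Otherwise they are all killed by a homomorphism $\psi$ from $kV$ to a field.
The group $\psi(V)$ has order $1$ or $p$, and we identify it with a subgroup
of $\F_p$. The conditions that $\psi$ be trivial at $t^ac$, $c\in C$, are
then finitely many homogeneous equations of degree $a$ for $t$ in the
infinite dimensional $\F_p$-space $K$. By the Chevalley--Warning theorem
they have a solution $t\ne0$. For this $t$ we have $\psi(e_{t^aC})=1$, a
contradiction.

{\bf Step 3:} {\it The left ideal
$\Lambda=\{f\in kU(K)\mid f(\gamma-1)\in I\}$ contains $1$.}

This left ideal contains $e_B$ and is stable under conjugation by
$\lambda(K^\times)$. By Step 2 with $a=1$, it maps onto $k(U(K)/Z(K))$. So
it contains an element $1+\sum_i(z_i-1)f_i$ with $z_i\in Z(K)$ and
$f_i\in kU(K)$. Let $C$ be the finite group generated by the $z_i$. Left
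multiplication by $e_C$ shows that $e_C\in\Lambda$. Step 2 with $a=2$,
applied to $\Lambda\cap kZ(K)$, now gives $1\in\Lambda$.\eop

\medskip
{\bf In Lemmas 3.3--3.7 we assume that $\ch K=0$.} Fix $s\in K^\times$ of
infinite order, with $s\in R^\times$ in the arithmetic case, and put
$\tau=\lambda(s)$. For finitely many given elements $w_i\in\widehat W$,
there is an integer $d\ge1$ such that
\begin{equation}
w_i\tau^jw_i^{-1}\in\Gamma\times\Gamma
\qquad\text{for all $i$ and all $j\in d\Z$.}\tag{3.1}
\end{equation}
In the field case we can take $d=1$. In the arithmetic case $d$ exists
because $\widehat W$ commensurates $\Gamma\times\Gamma$. We write
$w^{(j)}=\tau^jw\tau^{-j}$. By Theorem 2.3(b), for
$w\in\widehat W\setminus\{1\}$ the elements $w^{(j)}$, $j\in\Z$, are
pairwise distinct.

\stm{Lemma 3.3.}{\it For every $g\in\Gamma\cap\Omega$ there is a nonzero
$f\in kW$ with $f\cdot g\in I$.}

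\pf Let $w_0$ be the unipotent component of $g$. Apply Lemma 3.1 to the open
set $\Omega\setminus(w_0\cdot L)$, and group the terms by their unipotent
components. We obtain
$$v_0+v_1+\dots+v_r\in I,\qquad v_0=g,$$
where all elements of $\supp v_i$ have unipotent component $w_i$, and
$w_0,\dots,w_r$ are distinct. Choose $d$ as in (3.1). For $j\in d\Z$ we have
$$\tau^j\cdot v_i=\rho_{ji}\cdot v_i,\qquad\text{where }
\rho_{ji}=w_i^{(j)}w_i^{-1}\in W.$$
Let $\rho_j$ be the row $(\rho_{j0},\dots,\rho_{jr})$.

We claim that for every nonzero column $q=(q_0,\dots,q_r)^T$ over $kW$ there
is $j\in d\Z$ with $\rho_jq\ne0$. Indeed, if $i\ne l$ and the supports of
$\rho_{ji}q_i$ and $\rho_{jl}q_l$ meet, then
$$(w_l^{-1}w_i)^{(j)}\in w_l^{-1}(\supp q_l)(\supp q_i)^{-1}w_i.$$
This happens for only finitely many $j$. For all other $j$ there is no
cancellation in $\sum_i\rho_{ji}q_i$, and the claim follows.

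Suppose that we have chosen at most $r$ rows $\rho_j$, with entries in a
finitely generated subgroup $H$ of $W$, which are left linearly independent
over $D(H)$. They annihilate a nonzero column $q$ over $D(H)$. After
clearing denominators on the right, we may take $q$ over $kH$. Choose a new
row which does not annihilate $q$, and enlarge $H$ so that it contains the
entries of this row. The enlarged family is again independent. In this way
we obtain a finitely generated $H$ and $r+1$ rows which form an invertible
matrix over $D(H)$.

Clearing denominators on the left, we find $f_j\in kH$ and $0\ne f\in kH$
with $\sum_jf_j\rho_j=(f,0,\dots,0)$. Then
$$f\cdot g=\sum_jf_j\tau^j\cdot(v_0+\dots+v_r)\in I,$$
as required.\eop

\stm{Lemma 3.4.}{\it $I\cap k(\Gamma\cap U(K))\ne0$.}

\pf By Lemma 3.1, $n\equiv\sum_ic_ig_i$ with $g_i\in\Gamma\cap\Omega$. Let
$w_i$ be the unipotent component of $g_i$, and choose $d$ as in (3.1). By
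Lemma 3.3 there are nonzero $f_i\in kW$ with $f_i\cdot g_i\in I$. We shall
construct an element of $kW$ which sends every $g_i$ into $I$ but does not
annihilate $n$.

Let $t$ be an indeterminate. Let $\mathcal W$ be the group of all pairs
$$(x(t),y(t))\in U^-(K[t^{-1}])\times U(K[t])
\quad\text{with}\quad x(\infty)=y(0)=1.$$
It is torsion-free and nilpotent. By Theorem 2.3(a) and (b), conjugation by
$w_i\lambda(t)w_i^{-1}$ defines a homomorphism $\iota_i:W\to\mathcal W$. It
is injective, as one sees by setting $t=1$. Let $H$ be the finitely
generated subgroup of $\mathcal W$ generated by the supports of the elements
$\iota_i(f_i)$. By Theorem 2.4(a) there exists
$$0\ne F\in\bigcap_i\,kH\,\iota_i(f_i).$$

Let $j\in d\Z$. The element $w_i\tau^jw_i^{-1}$ normalizes $W$, preserves
$I$ and fixes $g_i$. Hence evaluation at $t=s^j$ maps $H$ into $W$, and the
value of $\iota_i(f_i)$ sends $g_i$ into $I$. Thus $F(s^j)\cdot g_i\in I$
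for all $i$, and so
$$F(s^j)\cdot n\in I\cap k(\Gamma\cap U^-(K))\,n.$$

It remains to show that this element is nonzero for some $j$. Let
$\xi,\xi'\in\supp F$, and suppose that $\xi(s^j)\cdot n=\xi'(s^j)\cdot n$
for infinitely many $j$. Write $\xi^{-1}\xi'=(x(t),y(t))$. Then
$x(t)n=ny(t)$ identically in $t$. The matrix entries on the left lie in
$K[t^{-1}]$ and those on the right lie in $K[t]$, so both sides are
constant. Hence $x=y=1$ and $\xi=\xi'$. Therefore, for almost all
$j\in d\Z$, there is no cancellation in $F(s^j)\cdot n$. Since
$n^{-1}U^-n=U$, left multiplication by $n^{-1}$ completes the proof.\eop

\stm{Lemma 3.5.}{\it The ideal $J=I\cap k(\Gamma\cap Z(K))$ of
$k(\Gamma\cap Z(K))$ is nonzero.}

\pf We use a standard shortening argument. Write a nonzero element of
$I\cap k(\Gamma\cap U(K))$ as $a=\sum_{i=1}^ra_iy_i$, where
$0\ne a_i\in k(\Gamma\cap Z(K))$ and the $y_i$ lie in distinct cosets of
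$Z(K)$. We may assume that $r$ is minimal and that $y_1=1$. For
$u\in\Gamma\cap U(K)$, the commutators $uy_iu^{-1}y_i^{-1}$ lie in $Z(K)$.
By the minimality of $r$,
$$0=uau^{-1}-a=\sum_{i=2}^r(uy_iu^{-1}y_i^{-1}-1)\,a_iy_i.$$
Since $kZ(K)$ is a domain, each $y_i$ commutes with the dense subgroup
$\Gamma\cap U(K)$ of $U$. By Theorem 2.3(c) we get $y_i\in Z(K)$, so
$r=1$.\eop

\medskip
We now show that $J$ is large. In the field case this is a statement about
invariant ideals, of the kind studied in [BE] and [PZ].

\stm{Lemma 3.6.}{\it Suppose that we are in the field case.}

(a) {\it If $\ch k>0$, then $\gamma-1\in I$ for some
$\gamma\in\Gamma\setminus\{1\}$.}

(b) {\it If $\ch k=0$, then $\omega(Z(K))^N\subset I$ for some $N\ge1$.}

\pf Write $V=Z(K)$ additively, and let $[v]\in kV$ be the element
corresponding to $v\in V$. We first prove that $[v]-1$ is nilpotent modulo
$J$ for every $v$. For this we must show that every homomorphism $\psi$ from
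$kV/J$ to a field is trivial on $V$. We write $\psi(v)$ for $\psi([v])$, and
we consider the $K$-subspace
$$V_\psi=\{v\in V\mid\psi(Kv)=\{1\}\}.$$

Let $f=\sum_{i=1}^mc_i[v_i]$ be a nonzero element of $J$, with the $v_i$
distinct. Conjugation by $\lambda(t)$ gives $\sum_ic_i\psi(t^2v_i)=0$ for
all $t\in K^\times$. Fix $h=(h_1,\dots,h_m)\in K^m$. Then
$\det\bigl(\psi((t+h_j)^2v_i)\bigr)_{i,j}=0$ for all but finitely many
$t\in K$. Expanding the determinant and dividing by $\psi(t^2\sum_iv_i)$, we
get
$$\sum_{\pi\in S_m}\operatorname{sgn}(\pi)\,
\psi\Bigl(\sum_jh_j^2v_{\pi(j)}\Bigr)\,
\psi\Bigl(2t\sum_jh_jv_{\pi(j)}\Bigr)=0$$
for these $t$. As a function of $t$, the left side is a linear combination
of additive characters of $K$, so its translates span a finite dimensional
space. As it has finite support and $K$ is infinite, it vanishes
identically. By the linear independence of distinct characters, there are
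$\pi\ne\pi'$ with
$$\sum_jh_j(v_{\pi(j)}-v_{\pi'(j)})\in V_\psi.$$
The space $K^m$ is not a finite union of proper subspaces, so one pair
$(\pi,\pi')$ works for all $h$. Hence $v_i-v_l\in V_\psi$ for some $i\ne l$.

Now apply this to the conjugates of $f$ under $\Gamma\cap L$. For every
$\ell\in\Gamma\cap L$ there are $i\ne l$ with
$\operatorname{Ad}(\ell)(v_i-v_l)\in V_\psi$. The group $\Gamma\cap L$ is
dense in $L$, because $\Gamma\cap\Omega=U^-(K)(\Gamma\cap L)U(K)$ is dense
in $\Omega$. As $L$ is irreducible, one pair $(i,l)$ works for all
$\ell\in L$. By Theorem 2.3(c), $V_\psi=V$. This proves the nilpotency.

(a) If $\ch k=p$ and $v\ne0$, then $[p^av]-1=([v]-1)^{p^a}\in J$ for large
$a$, and $p^av\ne0$.

(b) The logarithmic series defines an additive map $\log:V\to kV/J$ with
nilpotent values. Let $b_1,\dots,b_r$ be a $K$-basis of $V$, and choose
$N_0$ with $(\log b_i)^{N_0}=0$ for all $i$. By conjugation,
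$(\log(t^2b_i))^{N_0}=0$ for all $t\in K$. Every element of $K$ is a
difference of two squares. Hence $(\log v)^N=0$ for all $v\in V$, where
$N=2rN_0$. By polarization, every product of $N$ values of $\log$ is zero.
Since $[v]-1$ is a multiple of $\log v$ in $kV/J$, (b) follows.\eop

\medskip
In the arithmetic case, invariance under the torus does not suffice, and we
use the whole group $\varphi(\SL_2(R))$. The use of valuations below goes
back to Bergman [Be].

\stm{Lemma 3.7.}{\it In the arithmetic case, the image of $x_\theta(R)$ in
$k\Gamma/I$ spans a finite dimensional space.}

\pf Let $I'$ be the preimage of $I$ in $k\SL_2(R)$ under $\varphi$. Put
$$x(r)=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad
h(t)=\diag(t,t^{-1}),\qquad X=x(R).$$
We identify $X$ with $x_\theta(R)$, so that $J=I'\cap kX$. We first show
that every element of $X$ is algebraic over $k$ modulo $J$.

Suppose that $x(r_0)$ is not. Then there is a $k$-homomorphism $\psi$ from
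$kX/J$ to a field $E$ such that $\psi(x(r_0))$ is transcendental over $k$.
Choose a real valuation $\nu$ of $E$, trivial on $k$, which is nonzero at
$\psi(x(r_0))$. The map $r\mapsto\nu(\psi(x(r)))$ extends to a nonzero
$\Q$-linear map $\chi:K\to\R$. We can write $\chi=\sum_\sigma a_\sigma\sigma$
with $a_\sigma\in\C$, where $\sigma$ runs over the embeddings of $K$ in
$\C$. We reach a contradiction in three steps.

{\bf Step 1:} {\it Choice of a relation.}

The ideal $J$ is proper and, by Lemma 3.5, nonzero. So it contains an
element $1-\sum_{i=1}^mc_ix(r_i)$, where $m\ge1$ and the $r_i\in R$ are
distinct and nonzero. Let $\mathcal O$ be the ring of integers of $K$. The
points $(\sigma(q))_\sigma$, $q\in\mathcal O$, are Zariski dense in
$\C^{[K:\Q]}$. Hence there is a nonzero $q\in\mathcal O$ such that
$$\chi(\delta_{il})\ne0\quad\text{for all }i\ne l,\qquad
\text{where }\delta_{il}=(r_i^{-1}-r_l^{-1})q^{-2}.$$
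Conjugation by $\left(\begin{smallmatrix}1&0\\q&1\end{smallmatrix}\right)$
gives
$$a:=1-\sum_{i=1}^mc_ig_i\in I',\qquad
g_i=\begin{pmatrix}1-r_iq&r_i\\-r_iq^2&1+r_iq\end{pmatrix}.$$
Put $y_i=q^{-1}-r_i^{-1}q^{-2}$ and $z_i=-q^{-1}-r_i^{-1}q^{-2}$. A direct
computation shows that
\begin{equation}
h(t)\,g_i\,h(t)=x\bigl((t^2-1)y_i\bigr)\,g_i\,x\bigl((t^{-2}-1)z_i\bigr).
\tag{3.2}
\end{equation}
Let $\varepsilon$ be a positive power of $s$ such that
$\varepsilon-1\in q^2r_1\cdots r_mR$, and such that the numbers
$\sigma(\varepsilon)$ generate a torsion-free group $\Xi$. For $t$ in the
group $T=\langle\varepsilon\rangle$, the two outer factors on the right of
(3.2) lie in $X$. Put
$$u_i(t)=(t^2-1)y_i+(t^{-2}-1)z_i.$$

{\bf Step 2:} {\it There are $t_1,\dots,t_m\in T\setminus\{1\}$ such that
$\Delta=\det\bigl(x(u_i(t_j))\bigr)_{1\le i,j\le m}$, computed in the
commutative ring $kX$, satisfies $\psi(\Delta)\ne0$.}

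For $i\ne l$ we have
$$\chi\bigl(u_i(t)-u_l(t)\bigr)=2\chi(\delta_{il})
-\sum_\sigma a_\sigma\sigma(\delta_{il})
\bigl(\sigma(t)^2+\sigma(t)^{-2}\bigr).$$
This is a linear combination of characters of $T$ in which the trivial
character occurs, and it vanishes at $t=1$. So it is not constant.
Consequently, for distinct $\pi,\pi'\in S_m$, the function
$$(t_1,\dots,t_m)\longmapsto
\chi\Bigl(\sum_j\bigl(u_{\pi(j)}(t_j)-u_{\pi'(j)}(t_j)\bigr)\Bigr)$$
is not identically zero on $T^m$. These functions, and the functions
$\sigma(t_j)-1$, lie in the complex span of $\operatorname{Hom}(T^m,\Xi)$.
This span is the group algebra of a torsion-free abelian group, and so it is
a domain. Hence there is a point of $T^m$ where none of the functions
vanishes. At this point the $m!$ terms in the expansion of $\psi(\Delta)$
have distinct valuations, so $\psi(\Delta)\ne0$.

{\bf Step 3:} {\it For the same $t_j$ we have $\psi(\Delta)=0$.}

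Put $t_0=1$, and consider the $(m+1)\times m$ matrix over $k(X\times X)$
with entries
$$M_{ji}=\Bigl(x\bigl((t_j^2-1)y_i\bigr),\,
x\bigl((1-t_j^{-2})z_i\bigr)\Bigr),\qquad0\le j\le m,\quad1\le i\le m.$$
By (3.2), $h(t_j)g_ih(t_j)=M_{ji}\cdot g_i$. Let $f_j$ be $(-1)^j$ times the
minor obtained by deleting row $j$. Then $\sum_jf_jM_{ji}=0$ for every $i$.
Therefore $I'$ contains
$$b=\sum_{j=0}^mf_j\cdot\bigl(h(t_j)\,a\,h(t_j)\bigr)
=\sum_{j=0}^mf_j\cdot h(t_j^2)=\sum_{j=0}^mb_j\,h(t_j^2),$$
where $b_j\in kX$ and $b_0=f_0\cdot1=\Delta$.

For $r\in R$, the operation $b\mapsto x(t_j^4r)b-bx(r)$ preserves $I'$ and
multiplies each coefficient $b_l$ by $x(t_j^4r)-x(t_l^4r)$. In particular it
removes the $j$th term. For $j=1,\dots,m$, choose $r'_j\in R$ with
$\chi((t_j^4-1)r'_j)\ne0$, and apply this operation with $r=r'_j$. We obtain
$$\Delta\prod_{j=1}^m\bigl(x(t_j^4r'_j)-x(r'_j)\bigr)\in J.$$
None of the factors of the product is killed by $\psi$. Hence
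$\psi(\Delta)=0$, which contradicts Step 2.

\medskip
Thus every element of $X$ is algebraic modulo $J$. Since $x(\mathcal O)$ is
a finitely generated abelian group, its span in $kX/J$ has finite dimension,
say $N$. By the finiteness of the class number, $R=\mathcal O[\eta^{-1}]$
for some $\eta\in\mathcal O\cap R^\times$. So $X$ is the increasing union of
the groups $x(\eta^{-2j}\mathcal O)$, $j\ge0$. Each of these is conjugate to
$x(\mathcal O)$ in $\SL_2(R)$, and so its span has dimension $N$. Therefore
$\dim kX/J=N$.\eop

\medskip
We can now solve Kaplansky's problem for the groups $G(K)^+$.

\stm{Theorem 3.8.}{\it Let $G$ be an isotropic, absolutely simple algebraic
group of adjoint type over an infinite field $K$. Let $\Gamma=G(K)^+$, and
let $k$ be any field.}

(a) {\it If $\ch k\ne\ch K$, then the only ideals of $k\Gamma$ are $0$,
$\omega(\Gamma)$ and $k\Gamma$. In other words, every $k\Gamma$-module on
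which $\Gamma$ acts nontrivially has zero annihilator.}

(b) {\it If $\ch k=\ch K$, then $k\Gamma$ has further ideals.}

(c) {\it If $\ch k=\ch K=0$, then an ideal of $k\Gamma$ is nonzero if and
only if it contains a power of $\omega(Z(K))$.}

\pf (a) Let $I$ be a nonzero ideal. By Lemmas 3.2 and 3.6(a), the normal
subgroup $\{\gamma\in\Gamma\mid\gamma-1\in I\}$ is nontrivial. By Theorem
2.2 it equals $\Gamma$, so $I\supset\omega(\Gamma)$.

(b) Since $Z(K)$ is infinite, for each $N$ we can choose
$z_1,\dots,z_N\in Z(K)$ successively so that their $2^N$ subproducts are
distinct. Then $\prod_i(z_i-1)\ne0$, so $\omega(Z(K))^N\ne0$. Let $E$ be a
field containing both $k$ and $K$. The group $Z(K)$ acts unipotently on
$E\otimes_K\g$. Hence the annihilator of this module in $k\Gamma$ contains a
power of $\omega(Z(K))$. It does not contain $\omega(\Gamma)$.

(c) This follows from Lemma 3.6(b) and the fact that
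$\omega(Z(K))^N\ne0$.\eop

\stm{Theorem 3.9.}{\it Let $R$ be a number field, or a ring of $S$-integers
in a number field with $R^\times$ infinite. Let $\widetilde G$ be a simply
connected Chevalley group with irreducible root system of any rank $\ge1$,
and let $\Gamma_R$ be $\widetilde G(R)$ modulo its center. Then $k\Gamma_R$
is just infinite for every field $k$. In particular, every infinite
dimensional irreducible $k\Gamma_R$-module has zero annihilator.}

\pf Let $I$ be a nonzero ideal. Call a subset of $\Gamma_R$ {\it small} if
its image spans a finite dimensional subspace of $k\Gamma_R/I$. Conjugates,
finite unions and finite products of small sets are small.

If $R$ is a ring of $S$-integers, then $x_\theta(R)$ is small by Lemma 3.7.
Suppose that $R=K$ is a number field. By Theorem 3.8(a) and (c), $I$
contains a power of $\omega=\omega(Z(K))$. The space
$\omega/\omega^2\cong k\otimes_\Z K$ is finite dimensional, and hence so is
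$kZ(K)/\omega^N$ for every $N$. So $x_\theta(R)$ is small in this case too.
By conjugation, $x_\alpha(R)$ is small for every long root $\alpha$.

If there are short roots, choose a subsystem of type $B_2$ or $G_2$, with
short simple root $\alpha$ and long simple root $\beta$. For $c=\pm1$, the
set of commutators $[x_\alpha(c),x_\beta(r)]$, $r\in R$, is small. In type
$B_2$ we have
$$[x_\alpha(1),x_\beta(r)]=x_{\alpha+\beta}(\pm r)\,x_{2\alpha+\beta}(\pm r),$$
and $2\alpha+\beta$ is long. So $x_{\alpha+\beta}(R)$ is small. In type
$G_2$, modulo the small subgroup
$x_{3\alpha+\beta}(R)\,x_{3\alpha+2\beta}(R)$, the commutator
$[x_\alpha(c),x_\beta(r)]$ equals
$x_{\alpha+\beta}(\pm cr)\,x_{2\alpha+\beta}(\pm c^2r)$, and these two
factors commute. The signs do not depend on $c$ or $r$. Multiplying the
commutators for $c=1$ and $c=-1$, we see that $x_{2\alpha+\beta}(2R)$ is
small. As $R/2R$ is finite, $x_{2\alpha+\beta}(R)$ is small.

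All short roots are conjugate under the Weyl group, so all root subgroups
are small. By Theorem 2.5 and the remark following it, $\Gamma_R$ is a
finite product of root subgroups. Hence $\dim k\Gamma_R/I<\infty$.\eop

\stm{Remark.}The proof of Theorem 3.9 needs a unit of infinite order. It
does not apply to $\PSL_n(\Z)$ with $n\ge3$, and we do not know whether the
conclusion holds for these groups. It fails for $\PSL_2(\Z)$, which has
nontrivial normal subgroups of infinite index. When $\ch k=\ch K>0$, we have
not described the ideals whose existence is asserted in Theorem 3.8(b).

\sect{REFERENCES}

\begin{description}

\item{[B]} B. Bekka, Operator-algebraic superrigidity for $\SL_n(\Z)$,
$n\ge3$, {\it Invent. Math.} 169 (2007), 401--425.

\item{[Be]} G. M. Bergman, The logarithmic limit-set of an algebraic
variety, {\it Trans. Amer. Math. Soc.} 157 (1971), 459--469.

\item{[BE]} C. J. B. Brookes and D. M. Evans, Augmentation modules for
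affine groups, {\it Math. Proc. Cambridge Philos. Soc.} 130 (2001),
287--294.

\item{[BGS]} V. Belyaev, R. Grigorchuk and P. Shumyatsky, On
just-infiniteness of locally finite groups and their $C^*$-algebras,
{\it Bull. Math. Sci.} 7 (2017), 167--175.

\item{[BHPS]} K. Bonvallet, B. Hartley, D. S. Passman and M. K. Smith, Group
rings with simple augmentation ideals, {\it Proc. Amer. Math. Soc.} 56
(1976), 79--82.

\item{[BT]} A. Borel and J. Tits, Groupes r\'eductifs, {\it Publ. Math.
IH\'ES} 27 (1965), 55--150.

\item{[GLZ]} X. Guo, R. Lu and K. Zhao, Classification of irreducible
Harish-Chandra modules over generalized Virasoro algebras, arXiv preprint,
2006.

\item{[GMR]} R. Grigorchuk, M. Musat and M. R{\o}rdam, Just-infinite
$C^*$-algebras, {\it Comment. Math. Helv.} 93 (2018), 157--201.

\item{[HZ]} B. Hartley and A. E. Zalesskii, Confined subgroups of simple
locally finite groups and ideals of their group rings, {\it J. London Math.
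Soc.} (2) 55 (1997), 210--230.

\item{[MRS]} A. V. Morgan, A. S. Rapinchuk and B. Sury, Bounded generation
of $\SL_2$ over rings of $S$-integers with infinitely many units,
{\it Algebra Number Theory} 12 (2018), 1949--1974.

\item{[P]} D. S. Passman, {\it The algebraic structure of group rings},
Wiley, New York, 1977.

\item{[PS]} A. Putman and A. Snowden, The Steinberg representation is
irreducible, {\it Duke Math. J.} 172 (2023), 775--808.

\item{[PT]} J. Peterson and A. Thom, Character rigidity for special linear
groups, {\it J. Reine Angew. Math.} 716 (2016), 207--228.

\item{[PZ]} D. S. Passman and A. E. Zalesskii, Invariant ideals of abelian
group algebras under the multiplicative action of a field, I, {\it Proc.
Amer. Math. Soc.} 130 (2002), 939--949.

\item{[Ta]} O. I. Tavgen, Bounded generation of Chevalley groups over rings
of algebraic $S$-integers, {\it Math. USSR-Izv.} 36 (1991), 101--128.

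\item{[Ti]} J. Tits, Algebraic and abstract simple groups, {\it Ann. of
Math.} 80 (1964), 313--329.

\item{[Z]} A. E. Zalesskii, Group rings of simple locally finite groups, in
{\it Finite and locally finite groups (Istanbul, 1994)}, Kluwer, Dordrecht,
1995, 219--246.

\end{description}

\end{document}
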